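\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\sgn}{\operatorname{sgn}}
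\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[A convex Dirac inequality]{A convex Dirac inequality and the conjecture of Salamanca-Riba and Vogan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We sharpen Parthasarathy's Dirac inequality for every real reductive group, replacing the ball by the convex hull of a Weyl group orbit. From this we deduce the conjecture of Salamanca-Riba and Vogan on hermitian representations containing a unitarily small $K$-type. The proof follows the signature of an invariant form along a path of Langlands parameters which runs to infinity.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{Arano}, Arano compared the unitary dual of the Drinfeld double of a $q$-deformed compact Lie group with that of the complexified group. He realizes a whole family of principal series on one $K$-module and writes their invariant forms by means of intertwining operators. He then shows that, on each finite dimensional isotypic component, the signature cannot change as the parameter moves to a point where the answer is known.

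In \cite{SV}, Salamanca-Riba and Vogan proposed to reduce the unitary dual of a real reductive group to the representations which contain a \emph{unitarily small} $K$-type. Their reduction rests on a conjectural test for nonunitarity \cite[Conjecture 5.7]{SV}. They also suggested that this test should come from a convex version of the Dirac inequality \cite[Section 6]{SV}. We prove such an inequality, and with it their conjecture, by a path argument that resembles Arano's.

Let $G$ be a real reductive group in Harish-Chandra's class, $K$ a maximal compact subgroup, $\fg=\fk\oplus\fp$ the complexified Cartan decomposition and $S$ a spin module for $\fp$. Take Cartan subalgebras $\ft\subset\fk$ and $\fh\subset\fg$ with $\ft\subset\fh$. Let $W$ be the Weyl group of $(\fg,\fh)$, and let $\rho$ and $\rho_c$ be half sums of positive roots for $\fg$ and $\fk$.

\begin{main}
Let $X$ be an irreducible $(\fg,K)$-module with infinitesimal character $\Lambda\in\fh^*$ and a nonzero invariant hermitian form.
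\begin{enumerate}
\item Let $E$ be an irreducible $\fk$-module of highest weight $\gamma$ occurring in $X\otimes S$. Then either
\[\re\Lambda\in\conv\big(W(\gamma+\rho_c)\big),\]
or the form on $\Hom_\fk(E,X\otimes S)$ has equally many positive and negative eigenvalues. In particular, the first alternative holds whenever $X$ is unitary.
\item Suppose that $X$ contains a unitarily small $K$-type with central part $z$, and that $\re\Lambda\notin z+\conv(W\rho)$. Then the form is indefinite on the sum of the unitarily small $K$-types of $X$.
\end{enumerate}
\end{main}

Part (2) is \cite[Conjecture 5.7]{SV}. As consequences we obtain:
\begin{itemize}
\item a system of linear inequalities on the infinitesimal character of a unitary representation, one system for each of its $K$-types,
\item the reduction of the unitary dual stated in \cite[Conjecture 0.6]{SV} and
\item the same linear inequalities for the unitary representations of Drinfeld doubles with almost real parameter.
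\end{itemize}

We compare this with earlier work. Parthasarathy's inequality \cite{P1,P2} says that $(\Lambda,\Lambda)\le\|\gamma+\rho_c\|^2$ for unitary $X$. When equality holds, $\Lambda$ is conjugate to $\gamma+\rho_c$ by the theorem of Huang and Pand\v{z}i\'c \cite{HP}. For unitary modules, part (1) contains both statements. For the trivial $K$-type, a convex bound goes back to Helgason and Johnson \cite{HJ}. Part (2) was proved for $U(p,q)$ by Wong \cite{Wong}. As far as we know, neither part was known for general $G$.

The closest general result is the FPP conjecture, proved by Davis and Mason-Brown \cite{DM} with the Hodge theory of Davis and Vilonen \cite{DV}. It also reduces the unitary dual by cohomological induction, and we expect that the second consequence above can be extracted from it as well. The Main Theorem is a different kind of statement. Its bound depends on the chosen $K$-type, and it applies to every hermitian module, where it locates the negative directions of the form.

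Our path is the ray $t\nu$, $t\ge1$, in the continuous Langlands parameter. In \cite{Arano} the signature stays constant because the rank of the form does. Along our ray the rank jumps, and we control the jumps by Vogan's signature formula for the Jantzen filtration \cite{Vogan}. That formula is usually applied while shrinking $\nu$ to $0$, as in \cite{ALTV}. Pushing a parameter to infinity is familiar from nonunitarity arguments such as those in \cite{Barbasch}. The new point is to prove that one particular signature is exactly zero. Unlike indefiniteness, this property is additive, so by induction every jump along the ray vanishes. Far out on the ray, the ordinary Dirac operator computes the signature.

\section{Preliminaries}
Let $\theta$ be the Cartan involution of $G$ with fixed point group $K$. Real Lie algebras carry the subscript $0$. Fix a $G$-invariant and $\theta$-invariant symmetric bilinear form $(\cdot,\cdot)$ on $\fg$ which is negative definite on $\fk_0$ and positive definite on $\fp_0$. We use it to regard weights as elements of $\fg$.

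The space $\fg_\R:=i\fk_0\oplus\fp_0$ is Euclidean. Let $U$ be the compact connected group of inner automorphisms of $\fg$ generated by $\exp\ad(i\fg_\R)$. Since $G$ is in Harish-Chandra's class, we have $\Ad(K)\subset U$.

For a $\theta$-stable Cartan subalgebra $\fh_0'$ of $\fg_0$, put $\fh'_\R:=\fh'\cap\fg_\R$. These spaces are all conjugate under $U$. If an infinitesimal character is represented by $\Lambda\in\fh'$, we write $\Lambda=\re\Lambda+i\im\Lambda$ with $\re\Lambda,\im\Lambda\in\fh'_\R$. The $U$-orbit of $\re\Lambda$ depends only on the infinitesimal character.

\begin{df}
For $x,y\in\fg_\R$, we write $x\preceq y$ if $x\in\conv(Uy)$.
\end{df}

This relation is transitive, depends only on the $U$-orbits of $x$ and $y$, and implies $\|x\|\le\|y\|$. The orthogonal projection $p\colon\fg_\R\to\fh'_\R$ is the average over a maximal torus of $U$, so
\begin{equation}\label{eq proj}
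p(y)\preceq y\qquad(y\in\fg_\R).
\end{equation}
By Kostant's convexity theorem \cite{Kostant}, for $x,y\in\fh'_\R$ we have $x\preceq y$ if and only if $x$ lies in the convex hull of the Weyl group orbit of $y$. Thus $\preceq$ expresses the conditions of the Main Theorem without reference to a Cartan subalgebra.

Fix a Cartan subalgebra $\ft_0$ of $\fk_0$ and a positive system for $(\fk,\ft)$. Let $W_\fk$ be the corresponding Weyl group and put $\ft_\R:=i\ft_0$. For $x\in\ft_\R$, let $\{x\}$ be the dominant element of $W_\fk x$. The centralizer $\fh$ of $\ft$ in $\fg$ is a Cartan subalgebra.

For an orthogonal representation $V$ of a compact Lie algebra, let $S(V)$ be a simple module over the Clifford algebra of $V$, viewed as a unitary representation of the Lie algebra. If $\pm\beta_1,\dots,\pm\beta_m$ are the nonzero weights of $V$, the character of $S(V)$ is a positive multiple of
\[\prod_{j=1}^m(e^{\beta_j/2}+e^{-\beta_j/2}).\]
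Hence $S(V)$ is self-dual, and $S(V\oplus V')$ has the same irreducible constituents as $S(V)\otimes S(V')$. The module $S(\fk)$ is a multiple of the irreducible $\fk$-module of highest weight $\rho_c$. We put $S:=S(\fp)$.

Throughout the paper, $E$ denotes a finite dimensional irreducible unitary representation of $\fk_0$. If its highest weight is $\gamma$, we put
\[\kappa_E:=\gamma+\rho_c.\]
For a $K$-type $\tau$, put $m_E(\tau):=\dim\Hom_\fk(E,\tau\otimes S)$. This is nonzero for only finitely many $\tau$.

By the \emph{signature} of a possibly degenerate hermitian form on a finite dimensional space, we mean the number of positive eigenvalues minus the number of negative ones.

\begin{df}
Let $X$ be an admissible $(\fg,K)$-module with an invariant hermitian form $b$. Let $\sig_\tau(X,b)$ be the signature of the induced form on $\Hom_K(\tau,X)$, and put
\[\sig_E(X,b):=\sum_\tau m_E(\tau)\sig_\tau(X,b).\]
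\end{df}

Decomposing $X$ into $K$-types, we see that $\sig_E(X,b)$ is the signature of the induced form on $\Hom_\fk(E,X\otimes S)$. We call an irreducible module \emph{hermitian} if it has a nonzero invariant hermitian form. Such a form is unique up to a real scalar, so the condition $\sig_E(X)=0$ does not depend on its choice.

The next lemma is Parthasarathy's argument, applied to a form which need not be definite.

\begin{lem}\label{lem Dirac}
Let $X$ be an irreducible hermitian module with infinitesimal character $\Lambda$. If $\|\re\Lambda\|^2-\|\im\Lambda\|^2>\|\kappa_E\|^2$, then $\sig_E(X)=0$.
\end{lem}
\begin{proof}
We may assume that $H:=\Hom_\fk(E,X\otimes S)$ is nonzero. Let $(e_j)$ be an orthonormal basis of $\fp_0$, acting on $S$ by skew-adjoint operators of square $-1$. The Dirac operator $D=\sum_je_j\otimes e_j$ commutes with $\fk$. It is self-adjoint for the nondegenerate form $\langle\cdot,\cdot\rangle$ on $H$.

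By Parthasarathy's formula (\cite{P1}, see also \cite{HP}), $D^2$ acts on $H$ by the scalar $c=\|\kappa_E\|^2-(\Lambda,\Lambda)$. This scalar is real because $D^2$ is self-adjoint, so it is negative by assumption. Now $D$ is invertible and $\langle Dv,Dv\rangle=c\langle v,v\rangle$. The form is therefore equivalent to its negative.
\end{proof}

We also need the following standard d\'evissage (cf.\ \cite[Section 3]{Vogan}).

\begin{lem}\label{lem factors}
Let $Y$ be a $(\fg,K)$-module of finite length with a nondegenerate invariant hermitian form $b$. If $\sig_E$ vanishes on every hermitian composition factor of $Y$, then $\sig_E(Y,b)=0$.
\end{lem}
\begin{proof}
We use induction on the length. Let $Y'$ be an irreducible submodule. If $b$ is nonzero on $Y'$, then $Y=Y'\oplus Y'^\perp$ and the signatures add. Otherwise $Y'$ is isotropic. In that case $Y'^\perp/Y'$ has a nondegenerate invariant form, with the same signature as $Y$ on every $K$-type.
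\end{proof}

Next we relate the spin module to unitarily small $K$-types. Among the equivalent descriptions in \cite[Section 6]{SV}, we use the following one.

\begin{df}
Let $z\in\ft_\R$ be central in $\fg$. A $K$-type with a highest weight $\mu$ is \emph{unitarily small with central part $z$} if
\[\mu+2\rho_c\preceq z+2\rho.\]
\end{df}

When $K$ is disconnected, a $K$-type may have several highest weights. The condition does not depend on the choice, since the elements $\mu+2\rho_c$ are conjugate under $\Ad(K)\subset U$.

The following lemma is essentially contained in \cite[Section 6]{SV}. We give a direct proof.

\begin{lem}\label{lem small}
A $K$-type $\tau$ is unitarily small with central part $z$ if and only if there exists $E$ such that $m_E(\tau)\ne0$ and $\kappa_E\preceq z+\rho$.
\end{lem}
\begin{proof}
For $\xi\in\ft_\R$, let $h_\fk(\xi)$ (resp.\ $h_\fp(\xi)$) be half the sum of the positive eigenvalues of $\ad\xi$ on $\fk$ (resp.\ $\fp$). Then
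\[h_\fk(\xi)+h_\fp(\xi)=\max_{w\in W}(w\rho,\xi).\]
The maximum is attained at a point of $W\rho\cap\ft_\R$. Indeed, a regular element of $\ft_\R$ close to $\xi$ defines a $\theta$-stable positive system, and its half sum is such a point. So for $x\in\ft_\R$,
\begin{equation}\label{eq support}
x\preceq\rho\iff(x,\xi)\le h_\fk(\xi)+h_\fp(\xi)\text{ for all }\xi\in\ft_\R.
\end{equation}
We have $(\rho_c,\xi)\le h_\fk(\xi)$, with equality when $\xi$ is $\fk$-dominant. Let $\pm\beta_1,\dots,\pm\beta_m$ be the nonzero weights of $\fp$. The convex hull of the weights of $S$ is
\[Z=\Big\{\sum_jc_j\beta_j\ \Big|\ |c_j|\le\tfrac12\Big\}=\{x\in\ft_\R\mid(x,\xi)\le h_\fp(\xi)\text{ for all }\xi\}.\]
It is invariant under $W_\fk$. By \eqref{eq support}, we have
\begin{equation}\label{eq Z}
x+\rho_c\preceq\rho\qquad(x\in Z).
\end{equation}

Assume that $m_E(\tau)\ne0$ and $\kappa_E\preceq z+\rho$. Some $\fk$-constituent of $\tau$ occurs in $E\otimes S$, so its highest weight is $\mu=\kappa_E-\rho_c+x$ for a weight $x$ of $S$. Then
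\[\mu+2\rho_c-z=(\kappa_E-z)+(x+\rho_c)\preceq2\rho,\]
and $\tau$ is unitarily small.

Conversely, assume $\mu+2\rho_c\preceq z+2\rho$ and put $\mu':=\mu-z$. By \eqref{eq support}, we have $(\mu',\xi)\le2h_\fp(\xi)$ for $\fk$-dominant $\xi$. Since $(\mu',\xi)\le(\mu',\{\xi\})$, this holds for all $\xi$. Hence $\mu'=\sum_jc_j\beta_j$ with $|c_j|\le1$. Choose such an expression with $\sum_j|c_j|$ minimal, and change the signs of the $\beta_j$ so that all $c_j\ge0$.

The $\beta_j$ with $c_j>0$ satisfy no nontrivial linear relation with nonnegative coefficients, for subtracting a small multiple of it would decrease $\sum_jc_j$. So there is a regular $\xi\in\ft_\R$ on which they are all positive. We choose the signs of the remaining $\beta_j$ so that they are positive on $\xi$ too. Then $y:=\frac12\sum_j\beta_j$ is an extreme point of $Z$, and $\mu'-y\in Z$.

We can arrange that $y$ is $\fk$-dominant. Suppose that $\alpha$ is a positive root of $\fk$ with $a:=-(y,\alpha^\vee)>0$. Then $\mu'-s_\alpha y=\mu'-y-a\alpha$ lies on the segment from $\mu'-y$ to
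\[s_\alpha(\mu'-y)=\mu'-y-\big(a+(\mu',\alpha^\vee)\big)\alpha,\]
so it belongs to $Z$. We replace $y$ by $s_\alpha y$ and repeat. The process stops because $(y,\rho_c)$ increases.

A dominant extreme point $y$ of $Z$ is the highest weight of a constituent of $S\simeq S^*$. By \cite{PRV}, the tensor product of the module of highest weight $\mu$ with the dual of the module of highest weight $y$ contains the module $E$ of highest weight $\{\mu-y\}$. Thus $m_E(\tau)\ne0$. Finally, $\kappa_E-z=\{\mu'-y\}+\rho_c\preceq\rho$ by \eqref{eq Z}.
\end{proof}

\section{Standard modules}
We use the following form of the Langlands classification.

\begin{df}
A \emph{Langlands datum} $(P,\sigma,\nu)$ consists of a parabolic subgroup $P=MAN$, an irreducible tempered unitary representation $\sigma$ of $MA$, and an element $\nu\in\fa_0$ such that $(\nu,\alpha)>0$ for every root $\alpha$ of $\fa$ in $\fn$.
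\end{df}

Let $I(P,\sigma,\nu)$ be the module of $K$-finite vectors in the normalized induced representation $\Ind_P^G(\sigma\otimes e^\nu)$. We use this notation for arbitrary $\nu\in\fa_0$. By restricting functions to $K$, we realize all these modules on the $K$-module $\Ind_{K\cap M}^K\sigma$. The action of each element of $\fg$ is then affine in $\nu$. The inner product $\langle\cdot,\cdot\rangle_K$ given by integration over $K$ is a nondegenerate invariant sesquilinear pairing
\[I(P,\sigma,-\nu)\times I(P,\sigma,\nu)\to\mathbb C.\]
Let $\overline P$ be the opposite parabolic subgroup. For the next theorem, see \cite[Chapter IV]{BW} and \cite[Chapter 5]{Wallach}.

\begin{thm}\label{thm Langlands}
Let $(P,\sigma,\nu)$ be a Langlands datum.
\begin{enumerate}[(i)]
\item The module $I(P,\sigma,\nu)$ has finite length and a unique maximal proper submodule. This submodule is the kernel of the standard intertwining integral $I(P,\sigma,\nu)\to I(\overline P,\sigma,\nu)$, which converges and is real analytic in $\nu$ on each $K$-type. We denote the quotient by $J(P,\sigma,\nu)$.
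\item Every irreducible $(\fg,K)$-module is of this form, for a Langlands datum which is unique up to conjugation by $K$.
\item If $J(P',\sigma',\nu')$ is a composition factor of the maximal proper submodule of $I(P,\sigma,\nu)$, then $\|\nu'\|<\|\nu\|$.
\item There are a parabolic subgroup $M_1A_1N_1$ of $MA$, a discrete series representation $\delta$ of $M_1$ and $\eta\in\fa_{1,0}$ such that $\sigma$ is a direct summand of the representation induced from $\delta\otimes e^{i\eta}$.
\end{enumerate}
\end{thm}

Part (iii) is usually stated as follows: if $\nu$ and $\nu'$ are placed in the same closed positive chamber, then $\nu-\nu'$ is a nonzero combination of positive restricted roots with nonnegative coefficients. This gives
\[\|\nu\|^2-\|\nu'\|^2=\|\nu-\nu'\|^2+2(\nu-\nu',\nu')>0.\]

In the situation of (iv), write $\fm_1=\fk_1\oplus\fp_1$. Take a Cartan subalgebra $\ft_{1,0}$ of $\fk_{1,0}$. It is also a Cartan subalgebra of $\fm_{1,0}$, and after conjugation we may assume $\ft_1\subset\ft$. Let $\lambda\in i\ft_{1,0}$ be a Harish-Chandra parameter of $\delta$. With respect to the Cartan subalgebra $\fh_1:=\ft_1\oplus\fa_1$ of $\fg$, the infinitesimal character of $I(P,\sigma,\nu)$ is
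\begin{equation}\label{eq inf}
\Lambda=\lambda+\nu+i\eta,\qquad\re\Lambda=\lambda+\nu,\qquad(\lambda,\nu)=0.
\end{equation}
For $X=J(P,\sigma,\nu)$, we put
\[\ell(X):=\|\lambda\|^2=\|\re\Lambda\|^2-\|\nu\|^2.\]

\begin{lem}\label{lem height}
The function $\ell$ takes only finitely many values below any given bound. If $Y$ is a composition factor of the maximal proper submodule of $I(P,\sigma,\nu)$, then $\ell(Y)>\ell(J(P,\sigma,\nu))$.
\end{lem}
\begin{proof}
There are finitely many groups $M_1$ up to conjugacy. For each of them, the Harish-Chandra parameters lie in a translate of the character lattice of a compact torus. This proves the first assertion. The second follows from (iii) of Theorem \ref{thm Langlands}, since all composition factors have the same infinitesimal character.
\end{proof}

We now prove the convex inequality for the discrete part $\lambda$ of the parameter.

\begin{prop}\label{prop discrete}
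If $E$ occurs in $I(P,\sigma,\nu)\otimes S$, then $\lambda\preceq\kappa_E$.
\end{prop}
\begin{proof}
As a $K$-module, $I(P,\sigma,\nu)$ embeds in $\Ind_{K\cap M_1}^K\delta$. So there is a nonzero $\fk$-map $E\otimes S\to\Ind_{K\cap M_1}^K\delta$. After translation by a suitable $k\in K$, its image contains a function which is nonzero at the identity. The translation twists $E$ and $S$ by $\Ad(k)$, which changes neither the class of $S$ nor the $U$-orbit of $\kappa_E$. Evaluating at the identity, we may therefore assume
\[\Hom_{\fk_1}(E\otimes S,\delta)\ne0.\]

Let $\fr$ be the orthogonal complement of $\fk_1$ in $\fk$. Apply $1+\theta$ and $1-\theta$ to the nilradical of a parabolic subalgebra of $\fg_0$ with Levi factor $\fm_{1,0}\oplus\fa_{1,0}$. This shows that
\[\fp\simeq\fp_1\oplus\fa_1\oplus\fr\]
as $\fk_1$-modules, with trivial action on $\fa_1$. So $S$ has the same $\fk_1$-constituents as $S(\fp_1)\otimes S(\fr)$. Hence there is an irreducible $\fk_1$-module $E_1$ which occurs in both
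\[\delta\otimes S(\fp_1)\quad\text{and}\quad E\otimes S(\fr).\]

Consider the first occurrence. On the identity component of $M_1$, the representation $\delta$ is a finite sum of discrete series. Their parameters are conjugate to $\lambda$ under the Weyl group $W_1$ of $(\fm_1,\ft_1)$. We may assume that $\lambda$ is the parameter of a summand which contributes $E_1$. Take the positive system of $(\fm_1,\ft_1)$ which makes $\lambda$ dominant, and let $\rho_{c,1}$ and $\rho_{n,1}$ be the half sums of its compact and noncompact roots. Let $Q_+$ be the set of sums of positive roots, including $0$.

The highest weight of every $\fk_1$-type of this discrete series lies in $\lambda+\rho_{n,1}-\rho_{c,1}+Q_+$ (see \cite[Theorem 9.20]{Knapp} and \cite[Chapters 6 and 8]{Wallach}). The weights of $S(\fp_1)$ lie in $-\rho_{n,1}+Q_+$. The highest weight $\gamma_1$ of $E_1$ is a sum of one element of each kind, so
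\[\kappa_1:=\gamma_1+\rho_{c,1}\in\lambda+Q_+.\]
For $\xi\in i\ft_{1,0}$ with dominant $W_1$-conjugate $\xi^+$, it follows that
\[(\lambda,\xi)\le(\lambda,\xi^+)\le(\kappa_1,\xi^+)\le\max_{w\in W_1}(w\kappa_1,\xi).\]
Thus $\lambda\in\conv(W_1\kappa_1)$, and in particular $\lambda\preceq\kappa_1$.

Now consider the second occurrence. The element $\kappa_1$ is a weight of $E_1\otimes S(\fk_1)$, hence a $\ft_1$-weight of $E\otimes S(\fr)\otimes S(\fk_1)$. It is therefore the restriction to $\ft_1$ of a $\ft$-weight $y$ of $E\otimes S(\fk)$. All such weights lie in $\conv(W_\fk\kappa_E)$, so $y\preceq\kappa_E$. Since $y$ is orthogonal to $\fa_1$, its restriction $\kappa_1$ is its orthogonal projection to $\fh_{1,\R}$. By \eqref{eq proj}, we obtain
\[\lambda\preceq\kappa_1\preceq y\preceq\kappa_E.\qedhere\]
\end{proof}

The family of forms which we deform is due to Knapp and Zuckerman (see \cite[Chapter XVI]{Knapp}). We recall its construction to make the dependence on the parameter clear.

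\begin{lem}\label{lem family}
Assume that $J(P,\sigma,\nu)$ is hermitian, and put $I_t:=I(P,\sigma,t\nu)$ for $t>0$. There are invariant hermitian forms $b_t$ on $I_t$, real analytic in $t$ on each $K$-type, such that the radical of $b_t$ is the maximal proper submodule of $I_t$.
\end{lem}
\begin{proof}
The module $J(P,\sigma,\nu)$ embeds in $I(\overline P,\sigma,\nu)$, so its hermitian dual is $J(\overline P,\sigma,-\nu)$. By uniqueness of Langlands data, there is $w\in K$ such that
\[wPw^{-1}=\overline P,\qquad w\sigma\simeq\sigma,\qquad w\nu=-\nu.\]
Translation by $w$ and a fixed equivalence $w\sigma\simeq\sigma$ give an isomorphism $I(\overline P,\sigma,t\nu)\to I(P,\sigma,-t\nu)$, which is independent of $t$ as a map of $K$-modules. Composing it with the intertwining integral, we get an analytic family
\[T_t\colon I_t\to I(P,\sigma,-t\nu).\]

Put $b'_t(x,y):=\langle T_tx,y\rangle_K$. This is an invariant sesquilinear form. Since the image of $T_t$ is irreducible, its left and right radicals both equal the maximal proper submodule of $I_t$. By Schur's lemma,
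\[\overline{b'_t(y,x)}=c(t)\,b'_t(x,y)\]
for a scalar $c(t)$ of modulus one. The function $c$ is analytic because no $b'_t$ is zero. Choose an analytic square root of $c$ on $(0,\infty)$ and put $b_t:=c(t)^{1/2}b'_t$.
\end{proof}

\section{Deformation of signatures}
The path argument in \cite[Section 4]{Arano} uses forms of constant rank. The following lemma from \cite[Section 3]{Vogan} describes what happens where the rank drops.

\begin{lem}\label{lem Jantzen}
Let $(I_t,b_t)$ be as in Lemma \ref{lem family} and fix $t_0>0$. There is a filtration of $I_{t_0}$ by submodules $I^0\supset I^1\supset\cdots$, where $I^0=I_{t_0}$ and $I^1$ is the radical of $b_{t_0}$, with the following property. Each $I^n/I^{n+1}$ has a nondegenerate invariant hermitian form $b^n$, and for $t\ne t_0$ close enough to $t_0$ (depending on $E$),
\[\sig_E(I_t,b_t)=\sig_E(I_{t_0},b_{t_0})+\sum_{n\ge1}\sgn(t-t_0)^n\sig_E(I^n/I^{n+1},b^n).\]
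\end{lem}
\begin{proof}
Consider analytic germs $x(t)$ at $t_0$, with values in a finite sum of $K$-types, such that $b_t(x(t),v)=O((t-t_0)^n)$ for every vector $v$. Let $I^n$ be the space of their values at $t_0$. For two such germs, put
\[b^n(x(t_0),y(t_0)):=\lim_{t\to t_0}(t-t_0)^{-n}b_t(x(t),y(t)).\]
The action of $\fg$ is analytic in $t$ and $b_t$ is invariant. Hence $I^n$ is a submodule, and $b^n$ is invariant once it is well defined.

The remaining claims can be checked on each multiplicity space $\Hom_K(\tau,I_t)$. There $b_t$ can be diagonalized over the ring of analytic germs: choose a vector $x$ for which $b_t(x,x)$ has the least order of vanishing, split it off and repeat. We get an orthogonal basis $(x_j(t))$ in which each $b_t(x_j(t),x_j(t))$ is either $\pm(t-t_0)^{n_j}$ or identically zero. In the latter case put $n_j=\infty$.

Now $\Hom_K(\tau,I^n)$ is spanned by the $x_j(t_0)$ with $n_j\ge n$. The form $b^n$ is well defined and diagonal, with the entry $\pm1$ when $n_j=n$ and $0$ otherwise. This gives the formula for $\sig_\tau$. Only finitely many $\tau$ contribute to $\sig_E$.
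\end{proof}

The next theorem is part (1) of the Main Theorem.

\begin{thm}\label{thm main}
Let $X$ be an irreducible hermitian module with infinitesimal character $\Lambda$. If $\sig_E(X)\ne0$, then $\re\Lambda\preceq\kappa_E$.
\end{thm}
\begin{proof}
Fix $E$ and suppose that the statement fails for some $X$. For every counterexample $X$, the module $E$ occurs in $X\otimes S$, so $\ell(X)\le\|\kappa_E\|^2$ by Proposition \ref{prop discrete}. By Lemma \ref{lem height}, we can choose a counterexample $X=J(P,\sigma,\nu)$ for which $\ell(X)$ is maximal. The maximum is taken over all infinitesimal characters.

We use the notation of \eqref{eq inf}. The convex set $\conv(U\kappa_E)$ contains $\lambda$ by Proposition \ref{prop discrete}, but it does not contain $\lambda+\nu$. Hence $\nu\ne0$ and
\begin{equation}\label{eq ray}
\lambda+t\nu\not\preceq\kappa_E\qquad\text{for all }t\ge1.
\end{equation}
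Take $(I_t,b_t)$ as in Lemma \ref{lem family} and put $f(t):=\sig_E(I_t,b_t)$. This is also $\sig_E$ of the irreducible hermitian module $J(P,\sigma,t\nu)$ with the form induced by $b_t$. In particular $f(1)\ne0$.

We claim that $f$ is constant on $[1,\infty)$. Fix $t_0\ge1$, and let $Y$ be a hermitian composition factor of the radical of $b_{t_0}$. By Lemma \ref{lem height},
\[\ell(Y)>\ell(J(P,\sigma,t_0\nu))=\|\lambda\|^2=\ell(X),\]
so $Y$ is not a counterexample. The real part of its infinitesimal character is $\lambda+t_0\nu$, so \eqref{eq ray} forces $\sig_E(Y)=0$. By Lemma \ref{lem factors}, all terms with $n\ge1$ in Lemma \ref{lem Jantzen} vanish. Thus $f$ is constant near $t_0$, and the claim follows.

For large $t$, we have
\[\|\lambda\|^2+t^2\|\nu\|^2-\|\eta\|^2>\|\kappa_E\|^2.\]
Then $f(t)=0$ by Lemma \ref{lem Dirac}. This contradicts $f(1)\ne0$.
\end{proof}

\begin{cor}\label{cor Dirac}
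Let $X$ be an irreducible unitary module with infinitesimal character $\Lambda$.
\begin{enumerate}
\item If $E$ occurs in $X\otimes S$, then $\re\Lambda\preceq\kappa_E$.
\item Let $\mu$ be a highest weight of a $K$-type of $X$, and let $\rho_n$ be the highest weight of a constituent of $S$. Then
\[\re\Lambda\preceq\{\mu-\rho_n\}+\rho_c.\]
\end{enumerate}
\end{cor}
\begin{proof}
For a positive definite form, $\sig_E(X)=\dim\Hom_\fk(E,X\otimes S)$, so (1) follows from Theorem \ref{thm main}. By \cite{PRV}, the module of highest weight $\{\mu-\rho_n\}$ occurs in $X\otimes S$, which gives (2).
\end{proof}

If we move both sides to the dominant chamber of $\fh_\R$, the conclusion gives one linear inequality for each fundamental weight. Taking norms in (1), we get
\[(\Lambda,\Lambda)\le\|\re\Lambda\|^2\le\|\kappa_E\|^2,\]
which contains Parthasarathy's inequality. If the two ends are equal, then $\im\Lambda=0$ and $\Lambda$ is a vertex of $\conv(W\kappa_E)$. This is the theorem of \cite{HP} in the unitary case.

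We can now prove part (2) of the Main Theorem.

\begin{cor}\label{cor SV}
Let $X$ be an irreducible hermitian module with infinitesimal character $\Lambda$, which contains a unitarily small $K$-type with central part $z$. If $\re\Lambda\not\preceq z+\rho$, then the form is indefinite on the sum of the unitarily small $K$-types of $X$ with central part $z$.
\end{cor}
\begin{proof}
By Lemma \ref{lem small}, some $E$ with $\kappa_E\preceq z+\rho$ occurs in $X\otimes S$. Then $\re\Lambda\not\preceq\kappa_E$, so Theorem \ref{thm main} gives
\[\sum_\tau m_E(\tau)\sig_\tau(X)=0.\]
By the other direction of Lemma \ref{lem small}, every $\tau$ with $m_E(\tau)\ne0$ is unitarily small with central part $z$. At least one such $\tau$ occurs in $X$. The form is nondegenerate on the sum of these $K$-types. If it were definite there, the displayed sum would be nonzero.
\end{proof}

To state the reduction of the unitary dual, we recall some notation from \cite{SV}. Let $\mu$ be a highest weight of a $K$-type. Choose a positive system for $(\fg,\ft)$ which makes $\mu+2\rho_c$ dominant, and let $\rho$ be its half sum. Let $\lambda_u(\mu)$ be the point of the dominant cone nearest to $\mu+2\rho_c-2\rho$. For such a weight $\lambda_u$, let $G(\lambda_u)$ be its stabilizer in $G$. Let $\Pi_u^{\lambda_u}(G)$ be the set of classes of irreducible unitary representations having a lowest $K$-type with a highest weight $\mu$ such that $\lambda_u(\mu)=\lambda_u$.

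\begin{cor}
For every $\lambda_u$, the correspondence defined in \cite{SV} by cohomological induction is a bijection
\[\Pi_u^{\lambda_u}(G(\lambda_u))\to\Pi_u^{\lambda_u}(G).\]
\end{cor}
\begin{proof}
This is \cite[Conjecture 0.6]{SV}. It is shown in \cite[Section 5]{SV} that it follows from \cite[Conjecture 5.7]{SV} for the groups $G(\lambda_u)$. These groups are in Harish-Chandra's class, so Corollary \ref{cor SV} applies to them.
\end{proof}

Finally we return to the setting of \cite{Arano}. Let $K$ be connected and simply connected, and let $G$ be its complexification, viewed as a real group. For $0<q<1$, let $V_q(\lambda,\nu)$ be the irreducible admissible representations of the Drinfeld double of $K_q$, and let $V_1(\lambda,\nu)$ be those of $G$. They are parametrized as in \cite{Arano}: the minimal $K$-type has extremal weight $\lambda$, the parameter $\nu$ is complex, and $V_q(0,2\rho_c)$ is trivial. The parameter $\nu$ is \emph{almost real} if $|\log(q)(\im\nu,\alpha)|<2\pi$ for all roots $\alpha$, where short roots have square length $2$.

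\begin{cor}
Let $0<q\le1$ and let $\nu$ be almost real. If $V_q(\lambda,\nu)$ is unitary and contains the $K$-type of highest weight $\mu$, then
\[\lambda\pm\re\nu\in\conv\big(W_\fk(\{\mu-\rho_c\}+\rho_c)\big).\]
\end{cor}
\begin{proof}
By \cite[Section 4]{Arano}, $V_1(\lambda,\nu)$ is unitary and has the same $K$-type multiplicities as $V_q(\lambda,\nu)$. So we may take $q=1$. Then $\fg=\fk\oplus\fk$, $W=W_\fk\times W_\fk$, and $S$ is a multiple of the module of highest weight $\rho_c$. A weight $x$ of $\ft$ corresponds to the weight $(x/2,x/2)$ of $\fh$, and the two components of the infinitesimal character are $(\lambda\pm\nu)/2$. The assertion is now (2) of Corollary \ref{cor Dirac}.
\end{proof}

\end{document}
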